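# Horn's problem in randomized polynomial time, and the arithmetic hardness of tensor scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm for the search version of Horn's problem. Given feasible rational spectra, it constructs symmetric matrices with exactly these spectra whose sum has norm at most $2^{-b}$, in time polynomial in $b$ and the input length. More generally, every bounded-below sum of Busemann functions on the positive definite matrices can be minimized in polynomial time after an exponentially small random perturbation. The key is a polynomial diameter bound that does not depend on the weights.

Without the perturbation, these problems can evaluate arbitrary arithmetic circuits. Computing Brascamp–Lieb constants, or capacities of 3-tensors, to polynomially many bits is PosSLP-hard. Deciding whether a Brascamp–Lieb constant is infinite, or whether a 3-tensor lies in the null cone, is at least as hard as polynomial identity testing for general circuits.

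## 1. Introduction

Criscitiello and Kim [CK] developed horospherically convex optimization as a step towards polynomial-time algorithms for scaling problems. They single out two targets, Horn's problem and tensor scaling. We give an algorithm for the first and prove hardness results for the second. All running times are in the Turing model.

### 1.1 The problems and the best previous results

**Horn's problem.** Given $\lambda_1,\dots,\lambda_m\in\mathbb Q^n$, find Hermitian matrices $A_j$ with spectra $\lambda_j$ and $\sum_jA_j=0$.

Solvability was characterized by Klyachko [Kl] and Knutson–Tao [KT], and is decidable in polynomial time (see [BI]). Solutions with error $\varepsilon$ can be found in randomized time polynomial in $1/\varepsilon$ [Fr, BFGOWW]. Second-order methods [BFGOWW, HNW] depend only logarithmically on $1/\varepsilon$. However, they depend polynomially on the *diameter*, the distance to an approximate minimizer, and the known diameter bounds are exponential. A polynomial-time search algorithm is listed as open in [CK, §4.1].

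**Brascamp–Lieb constants.** Given surjections $B_j:\mathbb R^n\to\mathbb R^{n_j}$ and exponents $\alpha_j\ge0$, let $\mathrm{BL}\in(0,\infty]$ be the best constant in
$$\int\prod_j h_j(B_jx)^{\alpha_j}\,dx\le \mathrm{BL}\prod_j\Big(\int h_j\Big)^{\alpha_j}\qquad(h_j\ge0).$$
Garg, Gurvits, Oliveira and Wigderson [GGOW] decide finiteness and approximate $\mathrm{BL}$. Their running time is polynomial in the common denominator of the exponents, rather than in its bit length. Polynomial dependence on the bit length is known for computing $\mathrm{BL}$ when all $n_j=1$ [SV], and for deciding finiteness in rank two [HIOS]. See [Hi] for recent approximate algorithms in general rank.

**Tensor scaling.** The capacity of $T\in(\mathbb C^n)^{\otimes3}$ is
$$\operatorname{cap}(T)=\inf_{g_1,g_2,g_3\in \mathrm{SL}_n(\mathbb C)}\|(g_1\otimes g_2\otimes g_3)T\|.$$
The *null cone* is the set of tensors of capacity zero. Tensors can be scaled to marginal error $\varepsilon$ in time polynomial in $1/\varepsilon$ [BGOWW, BFGOWW, DSW], which gives an exponential-time test for the null cone. The barriers in [FR, CNW] apply to particular classes of optimization methods. We know of no earlier hardness result for either problem itself.

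### 1.2 New results

Write $\|\cdot\|$ for the operator norm of a matrix, $\|\cdot\|_F$ for its Frobenius norm, and $\operatorname{cond}g=\|g\|\|g^{-1}\|$.

Let $n\ge2$. Let $\lambda_1,\dots,\lambda_m\in[-1,1]^n$ be nonincreasing vectors with $\sum_{j,k}\lambda_{jk}=0$, and let $Z=(Z_1,\dots,Z_m)\in\mathrm{GL}_n(\mathbb R)^m$. For $g\in\mathrm{GL}_n(\mathbb R)$, take QR decompositions $gZ_j=Q_jR_j$, where $R_j$ has positive diagonal, and put
$$f_Z(g)=\sum_{j=1}^m\sum_{k=1}^n\lambda_{jk}\log (R_j)_{kk}.$$
This is a function of $P=g^Tg$. Up to an additive constant and an overall scale, it is the general sum of $m$ scaled Busemann functions on the positive definite matrices [BH, II.10; CK, Example 2]. The condition $\sum\lambda_{jk}=0$ is necessary for $f_Z$ to be bounded below.

**Theorem 1 (Horn's problem).** There is a randomized algorithm that, given a solvable instance $\lambda_1,\dots,\lambda_m\in\mathbb Q^n$ and $b\in\mathbb N$, outputs rational symmetric matrices $A_j$ with spectra exactly $\lambda_j$ and $\|\sum_jA_j\|_F\le2^{-b}$. The output is always correct. The expected running time is polynomial in $b$ and the bit length of the instance.

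**Theorem 2 (sums of Busemann functions).** Let $\sigma,\delta\in(0,1]$. Suppose the entries of $Z$ are independent, lie in $[-1,1]$, and have densities bounded by $1/\sigma$. With probability at least $1-\delta$, the following holds. If $f_Z$ is bounded below, then for every $\varepsilon\in(0,1)$:

(a) There is $g$ with $f_Z(g)\le\inf f_Z+\varepsilon$ and
$$\log\operatorname{cond}g=O\Big(n^3\log(mn)+n\log\frac1{\sigma\delta\varepsilon}\Big).$$
The implied constant is absolute.

(b) For rational $\lambda$, a deterministic algorithm finds a rational $g$ with $f_Z(g)\le\inf f_Z+\varepsilon$. Its running time, including the number of bits of $Z$ it reads, is polynomial in the bit length of $\lambda$ and $\log(1/(\sigma\delta\varepsilon))$.

This is a smoothed analysis in the sense of Spielman–Teng [ST], with only logarithmic dependence on the noise. One may start from any instance and add noise of size $2^{-b}$. For rational $\lambda$, this almost surely preserves boundedness from below (Lemma 8).

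A *straight-line program* computes an integer $N$ from the constant $1$ using $+,-,\times$. EquSLP is the problem of deciding whether $N=0$, and PosSLP is the problem of deciding whether $N>0$.

**Theorem 3 (scaling problems evaluate circuits).** From a straight-line program computing $N$, one can construct in polynomial time a rational $p>0$ and:

(a) a Brascamp–Lieb datum with matrix entries in $\{0,\pm1\}$, rational exponents and all $n_j\le3$, such that
$$\mathrm{BL}=|N|^{-p};$$

(b) a tensor $T\in\{0,\pm1\}^{n\times n\times n}$ such that
$$\operatorname{cap}(T)=\kappa\,|N|^{9p/n},$$
where $\kappa>0$ and $\log\kappa$ is computable to $b$ bits in polynomial time.

**Corollary 4.** EquSLP reduces to deciding whether $\mathrm{BL}=\infty$, and to null cone membership for 3-tensors. PosSLP reduces to approximating $\log\mathrm{BL}$ or $\log\operatorname{cap}(T)$ within $2^{-b}$, with $b$ in unary, even when these numbers are promised to be finite. The same statements hold for deciding whether $\inf f_Z=-\infty$ and for approximating $\inf f_Z$.

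EquSLP is equivalent to identity testing for general arithmetic circuits [ABKM]. So by [KI], if null cone membership for 3-tensors is in P, or even in NP, then either $\mathrm{NEXP}\not\subset\mathrm{P/poly}$ or the permanent has no polynomial-size arithmetic circuits.

PosSLP captures polynomial time with unit-cost exact rational arithmetic, and the sum-of-square-roots problem reduces to it. Its best known upper bound is the counting hierarchy [ABKM]. Our reductions apply to all algorithms, whether or not they are based on optimization.

**Scope.** We do not derandomize Theorem 1, and we do not rule out a randomized polynomial-time algorithm for the null cone. Theorem 2 gives linear convergence without strong convexity, as requested in [CK, §6], for explicit sums of Busemann functions. It does not settle the black-box version of that question.

**Idea of the diameter bound.** We differentiate the optimal value with respect to the input. This derivative is essentially $g^{-1}A_jg$, where $g$ is the minimizer and $A_j$ is symmetric. For a random input, a semialgebraic counting argument shows that it is at most singly exponential. Symmetry then forces every $A_j$ to be almost block diagonal across each large gap between the singular values of $g$. Such gaps can be shortened at almost no cost. Gap shortening was used in the commutative setting by Straszak and Vishnoi [SV].

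## 2. Preliminaries

Put $a_{jk}=\lambda_{jk}-\lambda_{j,k+1}$, with $\lambda_{j,n+1}=0$. Then $a_{jk}\ge0$ for $k<n$, and $\sum_{k<n}a_{jk}\le2$. If $z_{jk}$ are the columns of $Z_j$, then
$$f_Z(g)=\sum_{j,k}a_{jk}\log\|gz_{j1}\wedge\dots\wedge gz_{jk}\|.\tag{1}$$
The function is unchanged by $g\mapsto cQg$ for $c>0$ and orthogonal $Q$.

Let $\Pi_{jk}$ be the orthogonal projector onto the span of $gz_{j1},\dots,gz_{jk}$, and define
$$A_j(g)=\sum_ka_{jk}\Pi_{jk}=Q_j\operatorname{diag}(\lambda_j)Q_j^T.\tag{2}$$
For any matrix $X$, replacing $gZ_j$ by $(I+tX)gZ_j$ changes the $j$-th summand of $f_Z$ by
$$t\operatorname{tr}(XA_j(g))+O(t^2).\tag{3}$$
Thus the gradient of $f_Z$ is $\sum_jA_j(g)$. This link with Horn's problem goes back to [Kl, KLM].

Geodesics correspond to curves $e^{tX}g$ with $X$ symmetric. Along such a curve the terms of (1) with $k=n$ are affine. In an eigenbasis of $X$, each of the other logarithms has the form
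$$u(t)=\tfrac12\log\sum_Jc_Je^{2tx_J},\qquad c_J\ge0,\quad |x_J|\le\sqrt n\|X\|_F.$$
For the distribution proportional to $c_Je^{2tx_J}$, the derivative $u''$ is twice the variance of $x_J$, and $u'''$ is four times its third central moment. This and direct differentiation give
$$|u'''|\le4\sqrt n\|X\|_F\,u'',\qquad u''(0)=2\|(I-\Pi_{jk})X\Pi_{jk}\|_F^2\le\|X\|_F^2.\tag{4}$$
So $f_Z$ is geodesically convex, with second derivative at most $2m\|X\|_F^2$. Taking $X=-\frac1{2m}\sum_jA_j(g)$ gives
$$\Big\|\sum_jA_j(g)\Big\|_F^2\le4m\,(f_Z(g)-\inf f_Z).\tag{5}$$

Each $(R_j)_{kk}$ lies between the extreme singular values of $gZ_j$. Hence, if $\|Z_j^{\pm1}\|\le K$ for all $j$,
$$|f_Z(g)|\le mn(\log\operatorname{cond}g+\log K).\tag{6}$$

We use three standard facts from Kempf–Ness theory [KN; see also BFGOWW]. Let a product of groups $\mathrm{SL}_n(\mathbb C)$ act rationally on a Hermitian space, with the unitary subgroups preserving the norm. Let $\operatorname{cap}(v)$ be the infimum of the norm on the orbit of $v$.

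- **(KN1)** If $v$ is a critical point of the norm on its orbit, then $\operatorname{cap}(v)=\|v\|$.
- **(KN2)** If $v'$ is in the orbit closure of $v$, then $\operatorname{cap}(v')=\operatorname{cap}(v)$.
- **(KN3)** $\operatorname{cap}(v)>0$ if and only if some homogeneous invariant polynomial of positive degree is nonzero at $v$.

## 3. The diameter bound

Since the infimum of $f_Z$ need not be attained, we add a penalty. Fix $\eta\in(0,1]$ and set
$$\rho(g)=\log\|g\|_F-\tfrac1n\log|\det g|,\qquad F(Z,g)=f_Z(g)+\eta\rho(g).$$
We have
$$\tfrac1n\log\operatorname{cond}g\le\rho(g)\le\log\operatorname{cond}g+\log n.\tag{7}$$
In the sense of (3), the gradient of $\rho$ is $S(g)=gg^T/\|g\|_F^2-I/n$.

View $F(Z,\cdot)$ as a function on the positive definite matrices of determinant one. Its Riemannian Hessian is positive definite. Indeed, the second derivative of $\rho(e^{tX}g)$ is twice the variance of the eigenvalues of $X$ under a distribution with full support. So there is at most one critical point, and it is a nondegenerate global minimum.

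Let $\Omega$ be the set of $Z$ for which this critical point exists, and let $\varphi(Z)$ be the minimum value. By the implicit function theorem, $\Omega$ is open and $\varphi$ is smooth on it. Moreover, $\partial_Z\varphi$ equals $\partial_ZF$ evaluated at the minimizer. By (7), $\Omega$ contains every $Z$ for which $f_Z$ is bounded below.

**Lemma 5 (the optimal value is rarely steep).** There is $K=(mn)^{O(n^2)}/(\sigma\delta)$, independent of $\lambda$ and $\eta$, such that the following event $E_\eta$ has probability at least $1-\delta$:

- $\|Z_j^{\pm1}\|\le K$ for all $j$;
- if $Z\in\Omega$, every first partial derivative of $\varphi$ at $Z$ has absolute value at most $K(1+\varphi(Z)^2)$.

*Proof.* Fix all entries of $Z$ except one, called $t$. As a function of $t$ and $P=g^Tg$, $F$ is a real linear combination of the logarithms of $\operatorname{tr}P$, $\det P$, and the leading principal minors of the matrices $Z_j^TPZ_j$. Its partial derivatives are therefore rational functions of degree $O(mn^2)$, with a common denominator that is positive on the domain. Consider
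$$W_\pm=\{(t,P):\ P\succ0,\ \text{all }Z_j\text{ invertible},\ \partial_PF=0,\ \pm\partial_tF>0\}.$$
Each set is defined by $O(n^2)$ polynomial equations and inequalities of degree $O(mn^2)$ in at most $n^2$ variables.

A set defined by $s$ real polynomials of degree at most $d$ in $k$ variables has at most $(O(sd))^k$ connected components, whatever the coefficients [BPR, Ch. 7]. So $W_+$ and $W_-$ each have at most $\nu=(mn)^{O(n^2)}$ components.

Their projections to the $t$-axis are the sets $\{t:Z\in\Omega,\ \pm\partial_t\varphi>0\}$. Together these consist of at most $2\nu$ intervals. On each interval $\arctan\varphi$ is monotone, so it varies by at most $\pi$. By Fubini's theorem,
$$\mathbb E\left[\mathbf 1_\Omega\frac{|\partial_t\varphi|}{1+\varphi^2}\right]\le\frac{2\pi\nu}\sigma.$$
Take $K=4\pi\nu mn^2/(\sigma\delta)$. By Markov's inequality and a union bound over the $mn^2$ entries, the second condition fails with probability at most $\delta/2$.

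Always $\|Z_j\|\le n\le K$. A unit normal to $n-1$ columns of $Z_j$ has a coordinate of size at least $n^{-1/2}$. So the remaining column lies within distance $x$ of their span with probability at most $2x\sqrt n/\sigma$. Take $x=\sigma\delta/(4mn^{3/2})$. With probability at least $1-\delta/2$, all $mn$ such distances are at least $x$. Their reciprocals are the row norms of the $Z_j^{-1}$, so then $\|Z_j^{-1}\|\le\sqrt n/x\le K$. ∎

**Lemma 6 (shortening gaps).** Suppose $g$ minimizes $F(Z,\cdot)$ and $\|g^{-1}A_j(g)g\|_F\le L$ for all $j$, where $L\ge4$. Then for every $\tau>0$ there is $g_\tau$ with
$$\log\operatorname{cond}g_\tau\le n\tau,\qquad F(Z,g_\tau)\le F(Z,g)+4mn^3Le^{-\tau}.$$

*Proof.* The hypotheses are invariant under $g\mapsto cQg$. So assume $g=e^HU$, with $U$ orthogonal and $H=\operatorname{diag}(h_1,\dots,h_n)$, where $h_1\ge\dots\ge h_n=0$. Write $A_j=A_j(g)$.

All entries of $e^{-H}A_je^H$ have size at most $L$. Applying this to the entries $(a,b)$ and $(b,a)$, and using the symmetry of $A_j$, gives
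$$|(A_j)_{ab}|\le Le^{-|h_a-h_b|}.\tag{8}$$

Define a diagonal matrix $H^\tau$ by
$$h^\tau_n=0,\qquad h^\tau_a-h^\tau_{a+1}=\min(h_a-h_{a+1},\tau).$$
Put $g_\tau=e^{H^\tau}U=Dg$, where $D=e^{H^\tau-H}$. Then $\log\operatorname{cond}g_\tau\le n\tau$. We show that the gradient of $F$ at $g_\tau$ is small.

Let $C_j=DA_jD^{-1}$. If no gap between the indices $a$ and $b$ exceeds $\tau$, then $(C_j)_{ab}=(A_j)_{ab}$. Otherwise $\tau\le|h_a^\tau-h_b^\tau|\le|h_a-h_b|$, and
$$(C_j)_{ab}=(A_j)_{ab}\exp\big(\pm(|h_a-h_b|-|h^\tau_a-h^\tau_b|)\big).$$
By (8), both entries then have size at most $Le^{-\tau}$, and they have the same sign. Therefore
$$\|C_j-A_j\|_F\le nLe^{-\tau}.$$

Take a QR decomposition $DQ_j=Q'R'$. Since $g_\tau Z_j=Q'R'R_j$, we have $A_j(g_\tau)=Q'\operatorname{diag}(\lambda_j)Q'^T$. Also
$$Q'^TC_jQ'=R'\operatorname{diag}(\lambda_j)R'^{-1}=\operatorname{diag}(\lambda_j)+Y$$
with $Y$ strictly upper triangular. Hence
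$$\|C_j-A_j(g_\tau)\|_F=\|Y\|_F=\tfrac1{\sqrt2}\|C_j-C_j^T\|_F\le\sqrt2\,\|C_j-A_j\|_F.$$
It follows that $\|A_j(g_\tau)-A_j\|_F\le3nLe^{-\tau}$.

Next, $S(g)+I/n$ and $S(g_\tau)+I/n$ are diagonal. Their diagonals are the probability vectors proportional to $(e^{2h_a})$ and $(e^{2h_a^\tau})$. These are equal if no gap exceeds $\tau$. Otherwise let $r$ be the first index with $h_r-h_{r+1}>\tau$. The two vectors have the same conditional distribution on $\{1,\dots,r\}$, and each has mass at most $ne^{-2\tau}$ outside this set. So
$$\|S(g_\tau)-S(g)\|_F\le4ne^{-2\tau}\le nLe^{-\tau}.$$

Since $\sum_jA_j+\eta S(g)=0$, we conclude that
$$\Big\|\sum_jA_j(g_\tau)+\eta S(g_\tau)\Big\|_F\le4mnLe^{-\tau}.$$
The path $\tau\mapsto H^\tau$ is piecewise linear, with Frobenius speed at most $n^{3/2}$. By (3), $|\frac d{d\tau}F(Z,g_\tau)|\le4mn^3Le^{-\tau}$ almost everywhere. Since $g_\tau=g$ for large $\tau$, integrating from $\tau$ to $\infty$ proves the lemma. ∎

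**Proof of Theorem 2(a).** By the reverse Fatou lemma, with probability at least $1-\delta$ the event $E_{1/i}$ holds for infinitely many $i$. Fix such a $Z$, and assume $f_Z$ is bounded below.

The penalized minimum tends to $\inf f_Z$ as $\eta\to0$. So we can choose $\eta$ such that $E_\eta$ holds and $\varphi=\varphi(Z)\le\inf f_Z+\varepsilon/2$. Let $g$ be the corresponding minimizer.

For any matrix $V$,
$$g(Z_j+tV)=(I+t\,gVZ_j^{-1}g^{-1})\,gZ_j.$$
By (3), the derivative of $\varphi$ in this direction is $\operatorname{tr}(VZ_j^{-1}g^{-1}A_j(g)g)$. Thus the entries of $Z_j^{-1}g^{-1}A_j(g)g$ are partial derivatives of $\varphi$. Using $\|Z_j\|\le n$, we obtain
$$\|g^{-1}A_j(g)g\|_F\le L:=n^2K(1+\varphi^2).$$

Apply Lemma 6 with $\tau=\log(8mn^3L/\varepsilon)$. Then $\varphi\le F(Z,g_\tau)\le\varphi+\varepsilon/2$. Since $\rho\ge0$, this gives $f_Z(g_\tau)\le\inf f_Z+\varepsilon$.

It remains to bound $\tau$. We have $\tau\ge\max(1,\log K)$, so (6) and (7) give
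$$|\varphi|\le|F(Z,g_\tau)|+1\le3mn^2\tau.$$
Substituting this into the definition of $\tau$ yields $e^\tau\le80m^3n^9K\tau^2/\varepsilon$. Since $\tau^2\le3e^{\tau/2}$,
$$\tau\le2\log(240m^3n^9K/\varepsilon)=O\Big(n^2\log(mn)+\log\frac1{\sigma\delta\varepsilon}\Big).$$
Finally, $\log\operatorname{cond}g_\tau\le n\tau$. ∎

## 4. The algorithm

We use the box-constrained Newton method of [AGLOW, BFGOWW]. We include the analysis to show that the weights enter only through their bit length and that polynomial precision suffices.

**Proposition 7.** Let $\lambda$ be rational, and let an integer $\Delta\ge1$ and a rational $\varepsilon\in(0,1)$ be given. Suppose $\|Z_j^{\pm1}\|\le e^\Delta$ for all $j$, and some $g^\circ$ satisfies
$$\log\operatorname{cond}g^\circ\le\Delta,\qquad f_Z(g^\circ)\le\inf f_Z+\varepsilon.$$
Then a rational $g$ with $f_Z(g)\le\inf f_Z+4\varepsilon$ can be computed in time polynomial in $\Delta$ and the bit lengths of $\lambda$ and $\varepsilon$.

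*Proof.* Put $\gamma=3^{-\Delta}\varepsilon/(2n)$ and
$$G(g)=f_Z(g)+\gamma(\|g\|_F^2+\|g^{-1}\|_F^2).$$
This function attains its minimum $G^*$ at some $g^*$. Rescaling $g^\circ$ so that $\|(g^\circ)^{\pm1}\|\le e^{\Delta/2}$ shows that $G^*\le\inf f_Z+2\varepsilon$.

By (6), $G(I)-\inf f_Z\le3mn\Delta+2$. So every $g$ in $\mathcal S=\{G\le G(I)+1\}$ satisfies $\gamma\|g^{\pm1}\|^2\le3mn\Delta+3$. Hence $\|g^{\pm1}\|\le e^{\Delta'}$ on $\mathcal S$, for an explicit integer $\Delta'=O(\Delta+\log(mn/\varepsilon))$.

*One step.* Let $g\in\mathcal S$. For symmetric $X$, let $\ell(X)$ and $q(X)$ be the first and second derivatives of $u(t)=G(e^{tX}g)$ at $0$. Then $\ell$ is linear and $q$ is a positive semidefinite quadratic form.

If $\|X\|_F\le1/(8n)$, then $|u'''|\le u''/2$. For the terms of $f_Z$ this follows from (4). The regularizer satisfies it because it is a nonnegative combination of functions $e^{\pm2tx_i}$, where the $x_i$ are the eigenvalues of $X$. Thus $q(X)/2\le u''\le2q(X)$ on $[0,1]$, and
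$$\ell(X)+\tfrac14q(X)\le G(e^Xg)-G(g)\le\ell(X)+q(X).\tag{9}$$
The step minimizes $\ell+q$ over $\|X\|_F\le1/(8n)$ and replaces $g$ by $e^Xg$.

To bound its progress, take the polar decomposition $g^*g^{-1}=Qe^{X^*}$. Then $\|X^*\|_F\le2n\Delta'$ and $G(e^{X^*}g)=G^*$. Put $\theta=1/(16n^2\Delta')$ and $Y=\theta X^*$. By (9) and convexity,
$$(\ell+q)(Y/4)=\tfrac14\big(\ell(Y)+\tfrac14q(Y)\big)\le\tfrac14\big(G(e^Yg)-G(g)\big)\le-\tfrac\theta4(G(g)-G^*).$$

Start at $g_0=I$, and allow an additive error of $\theta\varepsilon/4$ in $G$ at each step. By induction the iterates stay in $\mathcal S$ and satisfy
$$G(g_t)-G^*\le(1-\theta/4)^t(G(I)-G^*)+\varepsilon.$$
After $O(\theta^{-1}\log(mn\Delta/\varepsilon))$ steps, $f_Z(g_t)\le G^*+2\varepsilon\le\inf f_Z+4\varepsilon$.

*Precision.* By (2)–(4), the coefficients of $\ell$ and $q$ are rational functions of $g$ and $Z$, computable by matrix products and inversions. Consider the region $\|g^{\pm1}\|\le e^{\Delta'+1}$, $\|Z_j^{\pm1}\|\le e^{\Delta+1}$. There, every inverted matrix has singular values between $e^{-O(\Delta+\Delta')}$ and $e^{O(\Delta+\Delta')}$. So these coefficients, and $G$ itself, have first derivatives bounded by $2^{\mathrm{poly}}$.

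It therefore suffices to truncate $Z$, evaluate $e^X$ by its Taylor series, and round each iterate, all to a fixed polynomial number of bits. The form $q$ computed from the truncated data is still positive semidefinite. So each subproblem can be solved to the required accuracy in polynomial time by the ellipsoid method [GLS]. ∎

**Proof of Theorem 2(b).** We may take $\varepsilon$ to be a power of two. Apply Proposition 7 with accuracy $\varepsilon/4$. Choose $\Delta$ at least $\log K$ and at least the bound of part (a) for that accuracy. ∎

The next lemma is known [Kl, KLM]. We include a proof of the form we need.

**Lemma 8.** For rational $\lambda$, the following are equivalent:

1. Horn's problem for $\lambda$ is solvable.
2. $f_Z$ is bounded below for almost every real $Z$.
3. $f_Z$ is bounded below for some real $Z$.

*Proof.* Clearly 2 implies 3. Statement 3 implies 1 by (2), (5) and compactness of the orthogonal group.

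Assume 1, and rescale $\lambda$ to be integral. For complex $Z$, set
$$v(Z)=\bigotimes_j\bigotimes_{k<n}(z_{j1}\wedge\dots\wedge z_{jk})^{\otimes a_{jk}}.$$
Let $Z_j^0$ be an ordered unitary eigenbasis of $A_j$ in a solution. For traceless Hermitian $X$, the derivative of $\log\|e^{tX}v(Z^0)\|$ at zero is $\operatorname{tr}(X\sum_jA_j)=0$. By (KN1) and (KN3), some homogeneous $\mathrm{SL}_n(\mathbb C)$-invariant $\Phi$ of positive degree is nonzero at $v(Z^0)$.

Thus $\Phi(v(Z))$ is a nonzero polynomial in $Z$, so it is nonzero for almost every real $Z$. For these $Z$, (KN3) gives $\operatorname{cap}(v(Z))>0$. When $\det g=1$, $f_Z(g)$ differs from $\log\|g\,v(Z)\|$ by a constant. Every real $g$ can be normalized to determinant one without changing $f_Z(g)$. This proves 2. ∎

**Proof of Theorem 1.** The case $n=1$ is trivial. Sort the spectra and rescale them into $[-1,1]$. Let $\varepsilon<1$ be the correspondingly rescaled target error.

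Sample the entries of $Z$ uniformly from $[0,1]$, generating bits only when they are read. By Lemma 8, $f_Z$ is almost surely bounded below. Run the algorithm of Theorem 2(b) with $\sigma=1$, $\delta=1/2$ and accuracy $\varepsilon^2/(16m)$, stopping at its time bound. By (5), with probability at least $1/2$ it returns $g$ with $\|\sum_jA_j(g)\|_F\le\varepsilon/2$.

Truncate $Z$ to polynomially many bits. By the precision estimates above, this changes the sum by at most $\varepsilon/2$. Now evaluate (2) exactly, using $\Pi=W(W^TW)^{-1}W^T$ for the projector onto the column span of $W$. The resulting matrices are rational and symmetric, with spectra exactly $\lambda_j$.

Check the norm of their sum in exact arithmetic. Repeat if the check fails or a singular matrix was encountered. The expected number of trials is at most two. ∎

## 5. Hardness

### 5.1 A normal form for programs

We use programs with nodes $1,\dots,s$, values $x_1,\dots,x_s$, and output $N=x_s$. Each node $k$ is either an *input*, with $x_k=1$, or a *gate*. A gate has two distinct operands $a,b<k$, and $x_k=x_ax_b$ or $x_k=x_a-x_b$.

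Let $c_k$ be the number of directed paths from $k$ to $s$, with $c_s=1$. We may assume that:

- distinct gates have distinct sets of operands;
- $1\le c_k<c_1$ for all $k\ne1$.

To arrange this, first rewrite $x+y$ as $x-((1-1)-y)$, and multiply the final result by $1$. Let node $1$ be the original constant. Replace each operation $x\circ y$ by three gates computing $(x\cdot o)\circ(y\cdot o')$, where $o,o'$ are fresh inputs. Then delete all nodes with no path to the output.

The first property is now clear. For the second, note that node $1$ is an operand of at least two gates, and every gate is reachable from node $1$. So $c_k<c_1$ for every gate. Each fresh input has the same path count as the single gate that uses it.

Put $p_k=c_k/(2c_1)$ and $p=p_s$. Since $c_1\le2^s$, these numbers have $O(s)$ bits. They satisfy
$$p_1=\tfrac12,\qquad0<p_k<\tfrac12\quad(k\ne1),\qquad p_i=\sum_{k:\ i\text{ is an operand of }k}p_k\quad(i<s).\tag{10}$$

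Both constructions below have small coefficients in the standard basis. We analyze them in a second basis that contains the values $x_i$. The reductions never compute this second basis.

### 5.2 Proof of Theorem 3(a)

Let $\omega_j$ be the wedge product of the rows of $B_j$. When $\sum_j\alpha_jn_j=n$, Lieb's theorem [Li] says that
$$\mathrm{BL}^2=\sup_{M_j\succ0}\frac{\prod_j(\det M_j)^{\alpha_j}}{\det\sum_j\alpha_jB_j^TM_jB_j}.$$
For a positive definite $d\times d$ matrix $M$ we have $\log\det M=\min_{P\succ0}(\operatorname{tr}MP-\log\det P-d)$. Applying this identity twice gives
$$-\log\mathrm{BL}=\inf_gf(g),\qquad f(g)=\sum_j\alpha_j\log\|g\omega_j\|-\log|\det g|.\tag{11}$$
For exponents in $[0,1]$, this $f$ is of the form (1).

Work in $\mathbb R^{2s}$ with basis $u_1,e_1,\dots,u_s,e_s$, and take the following maps.

| Map | Rows $r_1,r_2,\dots$ | Exponent |
|---|---|---|
| each node $i$ | $u_i,\ e_i$ | $1-p_i$ |
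| each input $i$ | $u_i+e_i$ | $p_i$ |
| each gate $x_k=x_a-x_b$ | $u_a+u_b+u_k,\ \ e_a+e_k,\ \ e_b-e_k$ | $p_k$ |
| each gate $x_k=x_ax_b$ | $u_a+u_k,\ \ e_a+u_b,\ \ e_b+e_k$ | $p_k$ |
| the output | $u_s$ | $p$ |

Put $v_i=u_i+x_ie_i$ and pass to the ordered basis
$$v_1,\dots,v_s,\ e_s,\dots,e_1.$$
The change of basis has determinant $\pm1$, so it preserves the infimum in (11). Call the last basis vector occurring in a vector its *pivot*.

For a difference gate, replace $r_1$ by
$$r_1+x_ar_2+x_br_3=v_a+v_b+v_k.$$
For a product gate, replace $r_1$ and $r_2$ by
$$r_1+x_ar_2+x_kr_3=v_a+x_av_b+v_k,\qquad r_2+x_br_3=e_a+v_b+x_be_k.$$
These operations preserve the wedge products. In both cases the three rows now have pivots $v_k,e_a,e_b$, each with coefficient $1$.

Similarly, the map of node $i$ can be given rows $v_i,e_i$, and an input map has the row $v_i$. The output row is $v_s-Ne_s$.

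Suppose $N\ne0$, so that the output row has pivot $e_s$ with coefficient $-N$. By (10), for each basis vector, the exponents of the maps having it as a pivot sum to $1$. In particular, $\sum_j\alpha_jn_j=2s$.

To bound $f(g)$ from below, we may assume by QR decomposition that $g$ is upper triangular. The coordinate of $g\omega_j$ indexed by its pivot set $I_j$ is then $\pm\prod_{i\in I_j}g_{ii}$, multiplied by $N$ for the output map. Bound each norm from below by this one coordinate. The diagonal entries cancel against $\log|\det g|$, leaving $f(g)\ge p\log|N|$.

For $g=\operatorname{diag}(t,t^2,\dots,t^{2s})$ with $t\to\infty$, the pivot coordinates dominate, so $f(g)\to p\log|N|$. Hence $\mathrm{BL}=|N|^{-p}$.

If $N=0$, the pivot of the output row is $v_s$, one position earlier, and all other pivots are unchanged. The same diagonal matrices give $f(g)=-p\log t+o(1)$. Hence $\mathrm{BL}=\infty$. ∎

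### 5.3 Proof of Theorem 3(b)

Tensor scaling has no exponents to choose, so the weights (10) must be forced by the tensor itself. We connect the gates by copies of the classical $G_2$-invariant 3-form in dimension seven.

**Construction.** For each node $i$ and each $r\in\{1,2,3\}$, take a seven-dimensional block with basis $u,e,h,\bar u,\bar e,\bar h,z$. We attach the indices $i$ and $r$ when needed. The total dimension is $n=21s$.

Regard $x\wedge y\wedge z$ as the signed sum of the six permutations of $x\otimes y\otimes z$. Let $T$ be the sum of the following terms.

- For each block, the form
$$u\wedge e\wedge h+\bar u\wedge\bar e\wedge\bar h+(u\wedge\bar u+e\wedge\bar e+h\wedge\bar h)\wedge z.$$
In the three blocks of node $1$, subtract $(u+e)\wedge\bar u\wedge z$ from it.
- For each input $i$, the term $(u_i^1+e_i^1)\wedge(u_i^2+e_i^2)\wedge(u_i^3+e_i^3)$.
- For each gate $x_k=x_ax_b$, in each copy $r$, the term
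$$\bar u_a\wedge\bar u_b\wedge u_k+\bar e_a\wedge\bar e_b\wedge e_k.$$
- For each gate $x_k=x_a-x_b$, in each copy $r$, the term
$$\bar u_a\wedge\bar u_b\wedge u_k+(\bar e_a\wedge\bar u_b-\bar u_a\wedge\bar e_b)\wedge e_k.$$
- The output term $\bar e_s^1\wedge\bar e_s^2\wedge\bar e_s^3$.

All entries of $T$ lie in $\{0,\pm1\}$. We will use the identity
$$\operatorname{cap}(g^{\otimes3}T)=|\det g|^{3/n}\operatorname{cap}(T)\qquad(g\in\mathrm{GL}_n(\mathbb C)),\tag{12}$$
which holds for every tensor.

**Step 1: degeneration.** In each block of node $i$, replace the basis vectors $u$ and $\bar e$ by
$$v=u+x_ie,\qquad w=\bar e-x_i\bar u.$$
This change has determinant one, so by (12) we may declare the new basis orthonormal. Omitting wedge signs, the block form becomes
$$veh+\bar uw\bar h+v\bar uz+ewz+h\bar hz.$$
For node $1$, the monomial $v\bar uz$ is absent.

An input term becomes $v_i^1v_i^2v_i^3$. A gate term becomes $\bar u_a\bar u_bv_k$ plus a linear combination of
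$$w_a\bar u_be_k,\qquad\bar u_aw_be_k,\qquad w_aw_be_k.$$

Let $d_i=s+1-i$. Multiply $w_i,h_i$ by $t^{d_i}$ and $e_i,\bar h_i$ by $t^{-d_i}$. This map has determinant one and fixes the block forms. As $t\to0$, the extra gate monomials vanish, because $d_a,d_b>d_k$. The output term tends to $N^3\bar u_s^1\bar u_s^2\bar u_s^3$.

Call the limit $T'$. By (KN2), $\operatorname{cap}(T)=\operatorname{cap}(T')$.

**Step 2: the support of $T'$.** The table lists the monomials $J$ of $T'$ and assigns a positive mass $\mu_J$ to each. Every coefficient in $T'$ is $1$, except that the output monomial has coefficient $N^3$.

| Monomial $J$ | Mass $\mu_J$ |
|---|---|
| $veh$ and $\bar uw\bar h$ in a block of node $i$ | $(2-p_i)/3$ |
| $ewz$ and $h\bar hz$ in a block of node $i$ | $(1+p_i)/3$ |
| $v\bar uz$ in a block of node $i\ne1$ | $(1-2p_i)/3$ |
| $v_i^1v_i^2v_i^3$ for an input $i$ | $p_i$ |
| $\bar u_a\bar u_bv_k$ for a gate $k$, in each copy | $p_k$ |
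| $\bar u_s^1\bar u_s^2\bar u_s^3$ | $p$ |

This list has three properties.

(i) *At each basis vector, the masses of the monomials containing it sum to $1$.*

This is immediate for $e,h,w,\bar h,z$. At $v_i$ and $\bar u_i$, the block monomials contribute $1-p_i$. By (10), the remaining monomials contribute $p_i$. Node $1$ is covered because $1-2p_1=0$.

(ii) *Two monomials share at most one basis vector.*

Within a block this holds by inspection. Every other monomial meets three different blocks, so it shares at most one vector with a block monomial. Among the non-block monomials, each $v_i^r$ occurs once and each $\bar u_s^r$ occurs once. Finally, distinct gates have distinct operand sets.

(iii) *The incidence vectors of the monomials are linearly independent.*

Suppose numbers $y_J$ sum to zero at every basis vector. In a given block, put $y=y_{ewz}$. The equations at $e,w,h,z$ give
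$$y_{veh}=y_{\bar uw\bar h}=-y,\qquad y_{h\bar hz}=y,\qquad y_{v\bar uz}=-2y.$$
The equation at $v$ then says that the input or gate monomial of this node has value $3y$. The equation at $\bar u$ says that the non-block monomials containing $\bar u$ have total value $3y$.

Working backwards from the output, the monomial of node $k$ therefore has value $c_ky_{\rm out}$. At node $1$ the monomial $v\bar uz$ is absent, so $y=0$ there. Hence $y_{\rm out}=0$, and all $y_J$ vanish.

**Step 3: the capacity.** Suppose $N\ne0$. By (iii), there is an invertible complex diagonal matrix $D$ such that $T''=D^{\otimes3}T'$ has coefficient $\sqrt{\mu_J}$ on every monomial $J$.

By (ii), the three marginals of $T''$, that is, the Gram matrices of its flattenings, are diagonal. This is the standard free-support argument, used also in [FR]. By (i), each marginal equals $2I$. So $T''$ is a critical point of the norm on its orbit, and (KN1) gives $\operatorname{cap}(T'')=\sqrt{2n}$.

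By (i) again,
$$|\det D|=\prod_J\Big|\prod_{i\in J}D_{ii}\Big|^{\mu_J}=|N|^{-3p}\prod_J\mu_J^{\mu_J/2}.$$
Now (12) gives
$$\operatorname{cap}(T)=\kappa|N|^{9p/n},\qquad\kappa=\sqrt{2n}\,\prod_J\mu_J^{-3\mu_J/(2n)}.$$

Suppose $N=0$. By (iii), some diagonal $D$ doubles the output monomial and fixes all the others. It fixes $T'$, while $|\det D|=2^p\ne1$ by (i). So (12) forces $\operatorname{cap}(T')=0$. ∎

### 5.4 Proof of Corollary 4

The statements about EquSLP follow directly from Theorem 3 and (11).

Since $p\ge2^{-s-1}$, an approximation oracle with $b=O(s)$ gives $\log|N|$ within $0.1$, for any program computing a nonzero integer $N$. We show that two such estimates decide PosSLP, using a scaled Newton iteration for the sign function.

Given a program for $N$, put $y=2N-1$ and $M_j=2^{2^j}$. Then $N>0$ exactly when $y>0$. Also $1\le|y|\le M_k$ for some $k$ linear in the program length.

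If $j\ge1$ and $1\le|y|\le M_j$, then
$$y'=\frac{y+M_j/y}{2M_{j-1}}$$
has the same sign as $y$ and satisfies $1\le|y'|\le M_{j-1}$. After $k$ such steps we have $1\le|y|\le2$.

Keep $y$ as an unreduced fraction $U/V$, using the updates
$$U'=U^2+M_jV^2,\qquad V'=2M_{j-1}UV.$$
The $M_j$ are obtained by repeated squaring, so the final $U$ and $V$ have polynomial-size programs.

The ratio $|U+3V|/|V|$ lies in $[4,5]$ if $N>0$, and in $[1,2]$ otherwise. Both integers are nonzero. Estimates of $\log|U+3V|$ and $\log|V|$ within $0.1$ distinguish the two cases. ∎
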